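\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\BP}{\mathbf P}
\newcommand{\K}{\mathbf K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]

\begin{document}

\title[Integral solutions of irregular isomonodromy equations]
{Algebraicity of integral solutions of irregular isomonodromy equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove the converse of Eisenstein's theorem for the
isomonodromy equations of Jimbo, Miwa and Ueno, in any rank and with any
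number of poles, provided that one pole has order at least three.
A solution whose Taylor coefficients at a nonsingular point lie in a finitely
generated ring is algebraic, whatever its initial value. For these equations,
this is the equivalence of integrality and algebraicity conjectured by Lam and
Litt. The main step is to show that a solution which is rational in the lowest
times of that pole, for one value of the other times, is algebraic in all the
times.
\end{abstract}

\maketitle

\section*{Introduction}

Let $r\geq1$, $k\geq2$, $n\geq0$ and $k_1,\ldots,k_n\geq0$ be integers.
We consider linear systems $\partial_z\psi=A(z)\psi$ of rank $r$ with
\begin{equation}\label{eq:A}
 A(z)=\sum_{m=0}^{k-1}A_{\infty,m}z^m
 +\sum_{i=1}^n\sum_{m=0}^{k_i}\frac{A_{i,m}}{(z-z_i)^{m+1}} .
\end{equation}
The condition $k\geq2$ provides a pole of order at least three at infinity.
We always make the assumptions of \cite{JMU}. Namely,
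$A_{\infty,k-1}=kU$ with $U=\diag(u_1,\ldots,u_r)$ and the $u_a$ distinct,
and the eigenvalues of $A_{i,k_i}$ are distinct if $k_i\geq1$ and distinct
modulo $\Z$ if $k_i=0$. Then there are formal solutions
\[
 \widehat Y(z)z^{\Theta}e^{Q(z)},\qquad
 \widehat Y_i(z)(z-z_i)^{\Theta_i}e^{Q_i(z)}
\]
at $\infty$ and at $z_i$. Here $\widehat Y=1+O(z^{-1})$,
$\widehat Y_i\in GL_r(\C[[z-z_i]])$, the matrices $\Theta,\Theta_i,Q,Q_i$ are
diagonal, $Q_i$ is a polynomial in $(z-z_i)^{-1}$ without constant term, and
\[
 Q(z)=Uz^k+\cdots+\diag(x_1,\ldots,x_r)\,z .
\]
The points $z_i$ and the coefficients of $Q$ and $Q_i$ are called the
\emph{times}. They range over a Zariski open subset $T$ of an affine space.
The deformations of (\ref{eq:A}) which preserve the exponents
$\Theta,\Theta_i$, the monodromy and the Stokes data are the solutions of
a completely integrable algebraic system
\begin{equation}\label{eq:JMU}
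 d_tA=\partial_z\Omega+[\Omega,A]
\end{equation}
on $T$, the Jimbo--Miwa--Ueno equation \cite{JMU}. Let $E_j$ be the $j$-th
diagonal matrix unit. The component of $\Omega$ along $x_j$ is
$zE_j+[B,E_j]$, where $B_{aa}=0$ and
$B_{ab}=(A_{\infty,k-2})_{ab}/(k(u_b-u_a))$. The solutions have the
Painlev\'e property in the following form (\cite{Miwa}, \cite{Mal};
see also \cite{Palmer}).

\begin{Theorem}[Miwa, Malgrange]\label{thm:PP}
Let $A(z;t)$ be a germ of solution of {\rm(\ref{eq:JMU})} at $t^0\in T$, and
let $\widetilde T$ be the universal covering of $T$ based at $t^0$.
There is a holomorphic vector bundle on $\BP^1\times\widetilde T$ with an
integrable meromorphic connection, having poles only along $z=z_i$ and
$z=\infty$, which in a meromorphic frame continues $d-A\,dz-\Omega$.
The frame degenerates only over a hypersurface of $\widetilde T$ not containing
the base point.
\end{Theorem}

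By Eisenstein's theorem, the Taylor coefficients of an algebraic function lie
in a finitely generated ring. Lam and Litt \cite[\S1.1]{LL1} conjectured the
converse for solutions of algebraic differential equations at nonsingular
points: an integral leaf of an algebraic foliation is algebraic.
Our main result is Theorem \ref{thm:main}, which proves this for the equation
(\ref{eq:JMU}), regarded as an equation for the isomorphism class of the system
(\ref{eq:A}). The rank, the number of poles and the initial value are arbitrary.
Integrality is in fact needed only in the directions $x_1,\ldots,x_r$.

The times $x_j$ range over all of $\C^r$, so a criterion of Borel--Dwork type
shows that an integral solution is rational in $x$ for the initial value of the
other times. The difficulty lies in those other times. If $r\geq3$ or $n\geq3$,
then $\widetilde T$ carries nonconstant bounded holomorphic functions, and such
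criteria do not apply to it. We show by a complex geometric argument that
rationality in $x$ already forces algebraicity in all the times. We first bound
the growth of a rational solution at $x=\infty$ (Theorem \ref{thm:growth}).
If the solution is bounded there, the system (\ref{eq:A}) is a direct image of a
rank one connection on a curve of genus zero. If it is not, there is at most one
finite pole (Theorem \ref{thm:poles}), and we obtain the remaining deformations
by substituting polynomials in $z$ for the times $x_j$.

The paper is arranged as follows. In \S1 we fix the notation and give a
criterion for algebraicity. In \S2 we state the main theorem and prove its
arithmetic part. In \S3 we prove the growth bound. We treat bounded solutions in
\S4 and the finite poles of unbounded solutions in \S5. In \S6 we carry out the
substitution and finish the proof.

Lam and Litt \cite[\S1.2]{LL1} proved their conjecture for isomonodromy
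equations with regular singularities when the initial value is a Picard--Fuchs
equation. In \cite{LL2} they study the related conjecture of Ekedahl,
Shepherd-Barron and Taylor, whose hypothesis concerns all the leaves at once.
Bost \cite[Theorem 3.4]{Bost} proved, over number fields, that integral leaves
uniformized by a Liouville manifold are algebraic. With Theorem \ref{thm:PP},
this covers the case $r=2$, $n\leq2$ of our result for algebraic initial values,
including the second and fourth Painlev\'e equations. In rank two, Diarra and
Loray \cite{DL} classified the algebraic solutions of irregular Garnier systems.
Our substitution is a relative of the pull-back construction used there.
The situation of \S\S3--5 is also close to the bispectral problem of \cite{DG}.
We do not treat systems all of whose poles have order at most two, such as the
Schlesinger system. Nor do we treat the stronger form of the conjecture in
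\cite{LL1}, where integrality is weakened to $\omega(p)$-integrality.

\section{Preliminary}

\subsection{Normalized solutions}

The \emph{graph} of a matrix $M$ has the vertices $1,\ldots,r$, and $a\neq b$ are
joined if $M_{ab}\neq0$ or $M_{ba}\neq0$. Conjugation by diagonal matrices does
not change the isomorphism class of (\ref{eq:A}). We remove this freedom as
follows.

\begin{Definition}\label{def:normal}
Let $A(z;t)$ be a germ of solution at $t^0$. Choose a spanning forest of the
graph of $A(z;t^0)$. For each edge, choose a corresponding entry of one of the
matrices $A_{*,m}$ which does not vanish at $t^0$. There is a diagonal matrix
$h$, whose entries are Laurent monomials in the chosen entries, such that the
chosen entries of $\bar A=hAh^{-1}$ are identically $1$. We call $\bar A$ the
\emph{normalization} of $A$, and the entries of the matrices $\bar A_{*,m}$ the
\emph{coordinates} of the solution.
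\end{Definition}

By Theorem \ref{thm:PP}, the coordinates are meromorphic on $\widetilde T$.

\begin{Lemma}\label{lem:rigid}
Let $A,A'$ be matrices of the form {\rm(\ref{eq:A})} with the same times and
exponents. Every rational solution $g$ of $\partial_zg=A'g-gA$ is a constant
diagonal matrix. An algebraic solution can ramify only at the simple poles.
In particular, it is rational if $n\leq1$.
\end{Lemma}

\begin{proof}
The matrix $g$ is holomorphic at the ordinary points. At a pole, write it in the
formal frames. Its diagonal entries are then constant. An off-diagonal entry
satisfies a rank one equation whose solution is a nonintegral power at a simple
pole, and has a nontrivial exponential factor at an irregular pole. So this entry
vanishes if it is a Laurent series, or a Puiseux series in the irregular case.
Hence a rational $g$ is holomorphic on $\BP^1$ and diagonal at infinity.
Finally, a covering of $\BP^1$ cannot ramify over exactly one point.
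\end{proof}

\subsection{A criterion for algebraicity}\label{ss:RH}

By a \emph{connection} we mean a system $\partial_z-M$ with $M\in M_r(\C(z))$,
taken up to gauge transformations in $GL_r(\C(z))$. For $\tilde t\in\widetilde T$
lying over $t$, let $\cV_{\tilde t}$ be the connection given by Theorem
\ref{thm:PP}. By the irregular Riemann--Hilbert correspondence
(see \cite[Ch.~6]{Sibuya}), it is the unique connection which has the times $t$,
apparent singularities being ignored, and whose monodromy and Stokes data are
transported continuously from $t^0$.

We record the Stokes data at infinity as follows. Fix $\theta$ such that the
numbers $\mathrm{Re}(u_ae^{\sqrt{-1}k\theta})$ are distinct at $t^0$. On each of
the $2k$ rays $\arg z=\theta+m\pi/k$, the \emph{growth rate}
$\lim|z|^{-k}\log\|\psi(z)\|$ takes $r$ distinct values on the nonzero solutions,
and so defines a flag. Two consecutive flags are opposite and cut out the lines
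spanned by the canonical sectorial solutions. So these \emph{Stokes flags}
determine the Stokes data. Let $T_\infty\subset T$ be the locus where the $z_i$
and the $Q_i$ are those of $t^0$. The correspondence gives the following.

\begin{itemize}
\item[$(*)$] Let $\cM$ be a connection whose exponential part at infinity defines
a point $t\in T_\infty$ with leading coefficients close to those of $t^0$.
Suppose that there is an isomorphism between $\cM$ and $\cV_{t^0}$ which is
meromorphic on $\C$ and respects the Stokes flags. Then $\cM\cong\cV_{\tilde t}$,
where $\tilde t$ is given by the segment from $t^0$ to $t$.
\end{itemize}

\begin{Lemma}\label{lem:criterion}
Suppose that there are a countable field $K_0\subset\C$ and a nonempty open set
$V\subset\widetilde T$ such that, for every $\tilde t\in V$, the connection
$\cV_{\tilde t}$ can be defined over the algebraic closure $\overline{K_0(t)}$.
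Then the coordinates of the solution are algebraic functions on $T$.
\end{Lemma}

\begin{proof}
We may assume that $K_0$ contains the exponents and that $\bar A$ is holomorphic
and represents $\cV$ on $V$. Let $\tau$ be an automorphism of $\C$ over
$\overline{K_0(t)}$. The matrices $\bar A(z;\tilde t)$ and
$\tau\bar A(z;\tilde t)$ have the same times and exponents and define isomorphic
connections. By Lemma \ref{lem:rigid} they are diagonally conjugate. Both are
normalized, so they are equal. Thus each coordinate $f$ has
$f(\tilde t)\in\overline{K_0(t)}$, and $P(t,f(\tilde t))=0$ for some nonzero
polynomial $P$ over $K_0$. There are only countably many $P$, so by Baire's
theorem one such relation holds identically.
\end{proof}

\subsection{Degrees and determinants}\label{ss:deg}

Put $\K=\C(x_1,\ldots,x_r)$ and $\partial_j=\partial/\partial x_j$. Unless we say
otherwise, $\deg$ is the total degree on $\K$, so that
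$\deg\partial_jf\leq\deg f-1$. We use once the \emph{degree along} a vector
$v\neq0$, which is the degree of $f(x+sv)$ in $s$. For it we have
$\deg\partial_jf\leq\deg f$. We extend a degree to $\K(z)$ by giving a weight to
$z$ or to some $z-z_i$. We write $[f]$ for the leading form of $f$, a weighted
homogeneous rational function. Given $\sigma\in\R^r$, we define the degree of a
matrix by
\[
 \deg M=\max_{a,b}\,(\deg M_{ab}-\sigma_a+\sigma_b).
\]
When a bound $\deg M\leq d$ is specified, $M^0$ denotes the matrix of the
homogeneous parts of the $M_{ab}$ of degree $d+\sigma_a-\sigma_b$. This is
compatible with products. We write $s^\sigma=\diag(s^{\sigma_a})$.

We use a determinant in the manner of Sato and Kashiwara \cite{SK}. Fix $j$ and
$\rho>0$, and give $\partial_j$ the degree $\rho$ and the leading form $\lambda$.
This defines a valuation on the ring $\K(z)[\partial_j]$, and on its skew field
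of fractions, whose associated graded ring is commutative. So the leading form of
a Dieudonn\'e determinant is well defined. For $M\in M_r(\K(z))$ we put
\[
 \chi_{j,\rho}(M)=[\det(\partial_j-M)].
\]

\begin{Lemma}\label{lem:det}
\begin{enumerate}
\item $\chi_{j,\rho}$ is invariant under gauge transformations and multiplicative
for block triangular matrices.
\item If $M$ is the companion matrix of a monic operator $P$, then
$\chi_{j,\rho}(M)=[P]$.
\item If $\deg M\leq\rho$, then $\chi_{j,\rho}(M)=\det(\lambda-M^0)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) and (2) follow from the multiplicativity of the Dieudonn\'e determinant and
its invariance under elementary operations. For (3), apply Gaussian elimination
with diagonal pivots. The principal minors of $\lambda-M^0$ are nonzero, so at
each step the top parts undergo the same elimination as $\lambda-M^0$.
\end{proof}

\section{Integral solutions and rationality in the lowest times}

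Since $k\geq2$, the locus in $T$ where all the times other than $x$ are those of
$t^0$ is a copy of $\C^r$. We call it the \emph{$x$-plane} and write $x^0$ for
its point $t^0$.

\begin{Theorem}\label{thm:main}
For a germ of solution of {\rm(\ref{eq:JMU})} at $t^0$, the following conditions
are equivalent.
\begin{enumerate}
\item Its coordinates are algebraic functions on $T$.
\item The Taylor coefficients of its coordinates at $t^0$ lie in a finitely
generated subring of $\C$.
\item Condition {\rm(2)} holds for the restrictions of the coordinates to the
$x$-plane.
\item The restrictions of the coordinates to the $x$-plane are rational functions.
\end{enumerate}
\end{Theorem}

The implication (1)$\Rightarrow$(2) is Eisenstein's theorem, and
(2)$\Rightarrow$(3) is trivial. We prove (3)$\Rightarrow$(4) now and
(4)$\Rightarrow$(1) in \S\S3--6. The next argument is that of Borel and Dwork
\cite{Dwork}. To allow transcendental initial values we integrate over the
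complex embeddings, as in Moriwaki's product formula \cite{Mor}.

\begin{Proposition}\label{prop:BD}
Condition {\rm(3)} implies condition {\rm(4)}.
\end{Proposition}

\begin{proof}
Write $\bar B=hBh^{-1}$. On the $x$-plane we have
\begin{equation}\label{eq:normalized}
 \partial_j\bar A=E_j+\bigl[\,zE_j+[\bar B,E_j]+(\partial_jh)h^{-1},\ \bar A\,\bigr].
\end{equation}
Let $w$ be the vector formed by the coordinates, the $z_i$ and the numbers
$1/(k(u_a-u_b))$. We may take $h_a=1$ at one vertex of each tree. Since the chosen
entries of $\bar A$ are constant, (\ref{eq:normalized}) expresses
$(\partial_jh)h^{-1}$ by polynomials in $w$ over $\Z$. So $\partial_jw$ is a
polynomial in $w$ over $\Z$. Let $f=\sum f_\alpha(x-x^0)^\alpha$ be a coordinate.
By induction, there is a constant $C$ such that $\alpha!f_\alpha$ is a polynomial
in $w(x^0)$ over $\Z$ of degree at most $C(|\alpha|+1)$, the sum of the absolute
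values of whose coefficients is at most $C^{|\alpha|}|\alpha|!$.

Let $S\subset\C$ be a finitely generated ring containing $w(x^0)$ and all the
$f_\alpha$. Let $y=(y_1,\ldots,y_e)$ be a transcendence basis of its field of
fractions, and let $S_0$ be the integral closure of $\Z[y]$ in that field.
Take $0\neq d\in\Z[y]$ with $S\subset S_0[1/d]$. At each of the finitely many
height one primes of $S_0$ containing $d$, the valuation of $\alpha!$ is
$O(|\alpha|)$. So, after replacing $d$ by a power, the elements
$f'_\alpha=d^{|\alpha|+1}f_\alpha$ have two properties. They lie in $S_0$, and
$|\iota f'_\alpha|\leq C_1^{|\alpha|+1}$ for all embeddings $\iota:S_0\to\C$ with
$|\iota y_1|=\cdots=|\iota y_e|=1$, where $C_1$ is independent of $\iota$.

Let $v=(v_1,\ldots,v_r)$ be variables and put
\[
 \phi_m=\sum_{|\alpha|=m}f'_\alpha v^\alpha,\qquad
 H_N=\det(\phi_{i+j+1})_{0\leq i,j<N}\in S_0[v].
\]
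Let $P_N\in\Z[y,v]$ be the norm of $H_N$. The functions $N^{-2}\log|P_N|$ are
uniformly bounded above on the unit torus in $(y,v)$.

The assumptions on (\ref{eq:A}) are preserved by embeddings of fields. So
$\iota f$ is a coordinate of the solution with initial value $\iota\bar A(z;t^0)$,
and it is meromorphic on $\C^r$. For each $v\in\C^r$ we can therefore write
$\sum\iota\phi_m(v)s^m=g_1(s)/g_2(s)$ with $g_1,g_2$ entire and $g_2(0)=1$.
Form the $2N\times2N$ matrix whose rows are the first $2N$ coefficients of
$s^ig_2$ and $s^ig_1$ for $0\leq i<N$. Dividing the rows by $g_2$, we see that its
determinant is $\pm\iota H_N(v)$. Cauchy's estimates on $|s|=\varrho$ give
$|\iota H_N(v)|\leq(2N)!\,M_\varrho^{2N}\varrho^{-N^2}$ for every $\varrho$, with
$M_\varrho$ independent of $N$.

Almost all points of the torus have algebraically independent $y$-coordinates.
Hence $N^{-2}\log|P_N|\to-\infty$ almost everywhere. By Fatou's lemma, the mean of
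$\log|P_N|$ over the torus is negative for large $N$. This mean is nonnegative for
a nonzero polynomial over $\Z$, so $H_N=0$ for large $N$. By Kronecker's criterion
$\sum\phi_ms^m\in\C(v,s)$, and so $f$ is rational.
\end{proof}

\section{Growth of rational solutions}

From now on we assume condition (4) of Theorem \ref{thm:main}. If the graph of
$A(z;t^0)$ is disconnected, the solution is block diagonal and each block is a
solution of smaller rank. In rank one, $A$ is a rational function of the times.
So we assume that $r\geq2$ and that the graph is connected.

A nonzero meromorphic function on $\C^r$ with rational logarithmic differential
has an algebraic divisor. It is therefore a rational function times the
exponential of a polynomial. By (\ref{eq:normalized}), this applies to the entries
of $h$. So there is a diagonal polynomial matrix $\ell(x)$ with $\Tr\ell=0$ such
that $e^{\ell}Ae^{-\ell}$ is rational on the $x$-plane. We now write $A=A(z,x)$
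and $B=B(x)$ for the matrices conjugated by $e^\ell$, and put
\[
 \Lambda_j=zE_j+W_j,\qquad W_j=[B,E_j]+D_j,\qquad
 D_j=\partial_j\ell=\diag(D_{j,1},\ldots,D_{j,r}).
\]
These matrices are defined over $\K(z)$ and satisfy
\begin{equation}\label{eq:flat}
 \partial_jA-\partial_z\Lambda_j=[\Lambda_j,A],\qquad
 \partial_i\Lambda_j-\partial_j\Lambda_i=[\Lambda_i,\Lambda_j].
\end{equation}
We call a matrix $\Pi$ \emph{horizontal} in $z$ if $\partial_z\Pi=[A,\Pi]$, and in
$x_j$ if $\partial_j\Pi=[\Lambda_j,\Pi]$.

Let $R(z,x)$ be the solution of $\partial_jR=\Lambda_jR$ with $R(z,x^0)=1$.
It is a gauge transformation from $A(z,x^0)$ to $A(z,x)$. The connection of
Theorem \ref{thm:PP} has no pole along $z=z_i$ in the directions $x_j$, so $R$ is
meromorphic on $\C\times\C^r$. The poles of $R^{\pm1}$ lie over those of the
$W_j$. Hence there is a polynomial $\delta(x)$ with $\delta(x^0)\neq0$ such that
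\begin{equation}\label{eq:delta}
 \delta R^{\pm1}\ \text{are entire},\qquad
 \delta A_{*,m}\ \text{and}\ \delta W_j\ \text{are polynomial}.
\end{equation}

The formal solution at infinity also solves the equations in $x$ \cite{JMU}.
We write it as $Ge^F$, where
\[
 G=1+\sum_{m\geq1}G_mz^{-m},\qquad
 F=Q+\Theta\log z+\ell+\sum_{m\geq1}\eta_mz^{-m}.
\]
Here $G_m,\eta_m\in M_r(\K)$, the $G_m$ have zero diagonal, the $\eta_m$ are
diagonal, and $G_1=B$. Thus
\begin{equation}\label{eq:formal}
 A=G(\partial_zF)G^{-1}+(\partial_zG)G^{-1},\qquad
 \Lambda_jG=G\,\partial_jF+\partial_jG .
\end{equation}
With $G_0=1$, the second equation reads
\begin{equation}\label{eq:rec}
 [E_j,G_{m+1}]=\partial_jG_m-W_jG_m+G_mD_j+\sum_{l=1}^mG_{m-l}\,\partial_j\eta_l .
\end{equation}
If $B$ were block diagonal, then so would be $G$ and $A$. Hence the graph of $B$
is connected.

\begin{Definition}
A pair $(\mu,\sigma)$ with $\mu\geq0$ and $\sigma\in\R^r$ is \emph{admissible} if
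$\deg W_j\leq\mu$ for all $j$. We denote by $\mu_0$ the least $\mu$ which occurs
in an admissible pair.
\end{Definition}

A number $\mu\geq0$ occurs if and only if $\deg D_j\leq\mu$ for all $j$ and the
mean of $\deg B_{ab}$ along every oriented cycle is at most $\mu$. Indeed, we can
then take for $\sigma_a$ the maximum of $\sum(\deg B_{bc}-\mu)$ over the oriented
paths starting at $a$. In particular we can choose $\sigma\in(\Z+\Z\mu)^r$.

\begin{Theorem}\label{thm:growth}
We have $\mu_0\leq1/(k-1)$. If $(\mu,\sigma)$ is admissible with $\mu=1/(k-1)$ and
we put $\deg z=\mu$, then $\deg A\leq1$.
\end{Theorem}

Two lemmas are needed for the proof. For an admissible pair with $\mu>0$ we put
$\deg z=\mu$, and take the top parts of $\Lambda_j,W_j,B,D_j$ in degree $\mu$.
By (\ref{eq:flat}), the matrices $\Lambda_j^0=zE_j+W_j^0$ commute with each other.
Hence so do the $W_j^0$.

\begin{Lemma}\label{lem:min}
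Let $(\mu_0,\sigma)$ be admissible with $\mu_0>0$. If all the $W_j^0$ are
nilpotent, then some $D_j^0$ is nonzero. The same holds if admissibility and
$\mu_0$ are defined by the degree along a vector.
\end{Lemma}

\begin{proof}
Suppose that all the $D_j^0$ vanish. By the minimality of $\mu_0$, there is an
oriented cycle with $B^0_{ab}\neq0$ on all its edges. For distinct $a,b,c$, the
$(a,b)$ entry of $[W_c^0,W_b^0]$ is $B^0_{ac}B^0_{cb}$, so this product vanishes.
For $a\neq b$ we have $2B^0_{ab}B^0_{ba}=\Tr(W_a^0W_b^0)=0$, because $W_a^0$ and
$W_b^0$ commute and are nilpotent. So there is no such cycle.
\end{proof}

\begin{Lemma}\label{lem:est}
Let $(\mu,\sigma)$ be admissible with $\mu>0$. Then
\[
 \deg G_m\leq m\mu,\qquad \deg\eta_m\leq(m+1)\mu+1,\qquad
 \deg A\leq\max\{(k-1)\mu,1\}.
\]
If $G^0$ is the termwise part of degree $0$ of $G$, then
\begin{equation}\label{eq:f}
 (G^0)^{-1}\Lambda_j^0G^0=\diag(f_{j,1},\ldots,f_{j,r}),\qquad
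 f_{j,a}=\delta_{ja}z+D^0_{j,a}+O(z^{-1}).
\end{equation}
Moreover $A^0$ is a Laurent polynomial in $z$, and it equals
$kz^{k-1}G^0U(G^0)^{-1}$ if $(k-1)\mu>1$.
\end{Lemma}

\begin{proof}
The diagonal part of (\ref{eq:rec}) determines $\partial_j\eta_m$, and the $j$-th
row determines the $j$-th row of $G_{m+1}$. By induction, $\deg G_m\leq m\mu$ and
$\deg\partial_j\eta_m\leq(m+1)\mu$ for all $j$. Euler's identity for the leading
forms then gives the bound on $\eta_m$. So every term of $G^{\pm1}$ has degree at
most $0$. Every term of $\partial_zF$ other than $kUz^{k-1}$ has degree at most
$1$ or less than $(k-1)\mu$. The assertions now follow from (\ref{eq:formal}),
since $A\prod(z-z_i)^{k_i+1}$ is a polynomial in $z$ and $[z-z_i]=z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
The second assertion is contained in Lemma \ref{lem:est}. Suppose that
$\mu=\mu_0>1/(k-1)$. We choose $\sigma$ so that the graph of $B^0$ is connected.
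This is possible because the graph of $B$ is connected: we can shift $\sigma$ by a
constant on one component of the graph of $B^0$ until a new edge appears.

By Lemma \ref{lem:est}, the idempotents $\Pi_a=G^0E_a(G^0)^{-1}$ are polynomials
in $z^{1-k}A^0$. Hence they lie in $M_r(\K[z^{-1}])$. So
$f_{j,a}=\Tr(\Pi_a\Lambda_j^0)$ is a Laurent polynomial in $z$. It is integral
over $\K[z]$, and therefore $f_{j,a}=\delta_{ja}z+D^0_{j,a}$.

Let $J$ be the set of those $a$ with $D^0_{j,a}=D^0_{j,1}$ for all $j$. For a
general linear combination of the $\Lambda_j^0$, the eigenvalues indexed by $J$
differ at $z=0$ from the other eigenvalues. So the spectral projector
$\sum_{a\in J}\Pi_a$ is regular at $z=0$, and hence independent of $z$.
Its coefficient of $z^{-1}$ is $[B^0,\sum_{a\in J}E_a]$. Since the graph of $B^0$
is connected, we get $J=\{1,\ldots,r\}$. As $\Tr D_j=0$, all the $D_j^0$ vanish.
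Then the eigenvalues $f_{j,a}(0)$ of $W_j^0$ vanish too. This contradicts Lemma
\ref{lem:min}.
\end{proof}

\section{Bounded solutions and coverings of genus zero}

We use Halphen's theorem in the form \cite[Theorem 2.4]{GUW}. It states that if
$M(s)$ is a rational matrix bounded at infinity and $\partial_s\psi=M\psi$ has a
fundamental solution meromorphic on $\C$, then it has a fundamental solution
$P(s)\diag(e^{\lambda_as})$. Here $P$ is rational and the $\lambda_a$ are the
eigenvalues of $M(\infty)$.

\begin{Lemma}\label{lem:Halphen}
Let $\delta(x^1)\neq0$, $v\in\C^r$ and $\sigma\in\Z^r$. Suppose that
$s^{-\sigma}\sum_jv_jW_j(x^1+sv)s^\sigma$ has a limit $W^\infty$ as $s\to\infty$.
Then there is a decomposition $1=\sum_f\Pi_f$ into nonzero orthogonal idempotents
over $\overline{\C(z)}$ with $\partial_z\Pi_f=[A(z,x^1),\Pi_f]$. It is indexed,
compatibly with the Galois action, by the distinct eigenvalues $f$ of
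$z\diag(v)+W^\infty$.
\end{Lemma}

\begin{proof}
By (\ref{eq:delta}), Halphen's theorem applies to
$\partial_s-\sum v_j\Lambda_j(z,x^1+sv)$ for every $z\in\C$, after the gauge
transformation $s^\sigma$. Take $z$ transcendental over a countable field of
definition. Rational solutions of a linear system descend to its field of
definition. So the system is isomorphic over $\overline{\C(z)}(s)$ to a direct sum
of the rank one systems $\partial_s-f$.

Let $\Pi_f(z,s)$ be the projectors onto the isotypic components. They are
canonical, and they are regular at the ordinary point $s=0$. By (\ref{eq:flat}),
$N=\partial_z\Pi_f-[A,\Pi_f]$ is horizontal in $s$, so it commutes with $\Pi_f$.
Differentiating $\Pi_f^2=\Pi_f$ gives $N=N\Pi_f+\Pi_fN$, and hence $N=0$.
Now put $s=0$.
\end{proof}

\begin{Proposition}\label{prop:bounded}
If $\mu_0=0$, then $\cV_{t^0}$ is the direct image of a rank one connection under
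a covering $\pi:\Sigma\to\BP^1$, all of whose components have genus zero.
The coordinates of the solution are algebraic functions on $T$.
\end{Proposition}

\begin{proof}
Take $(0,\sigma)$ admissible with $\sigma\in\Z^r$, and take $v$ with distinct
entries and $[\delta](v)\neq0$. The limits
$\Lambda_j^\infty=\lim_{s\to\infty}s^{-\sigma}\Lambda_j(z,x^0+sv)s^\sigma$ exist.
They commute, since $[\Lambda_i,\Lambda_j]$ has negative degree by
(\ref{eq:flat}). The matrix $\sum v_j\Lambda_j^\infty$ has the $r$ distinct
eigenvalues $v_az+O(1)$. Let $\pi:\Sigma\to\BP^1$ be the smooth projective model
of its spectral curve, and let $\infty_1,\ldots,\infty_r$ be the points over
infinity. The eigenvalue of $\Lambda_j^\infty$ on the eigenline is a rational
function on $\Sigma$. It is regular over $\C$ and equals $\delta_{ja}z+O(1)$ at
$\infty_a$. So it has exactly one simple pole, and the component through
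$\infty_j$ has genus zero. Every component contains some $\infty_j$.

The idempotents of Lemma \ref{lem:Halphen} now have rank one. Their images define
a rank one connection $d-\omega$ on $\Sigma$ with
$\cV_{t^0}\cong\pi_*(d-\omega)$. By Lemma \ref{lem:rigid}, $\pi$ ramifies only
over the simple poles of $A$. Over the ordinary points, $\omega$ has only simple
poles with integral residues, and we remove these by a rational gauge
transformation. Over the simple poles of $A$ it has at most simple poles. At the
$r$ points over an irregular pole, its polar parts of order at least two are the
entries of $dQ$ or $dQ_i$.

For $t$ near $t^0$, let $\pi_t:\Sigma_t\to\BP^1$ be the deformation of $\pi$
obtained by moving the points $z_i$. Since the genus is zero, there is a unique
form $\omega_t$ on $\Sigma_t$ with the same residues as $\omega$ and with the
higher polar parts prescribed by $t$. The monodromy of $d-\omega_t$ is determined
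by the residues, and the Stokes matrices of $\pi_{t*}(d-\omega_t)$ are trivial.
So $\cV_t\cong\pi_{t*}(d-\omega_t)$. A covering branched only over the $z_i$ is
defined over the algebraic closure of $\mathbf Q(z_1,\ldots,z_n)$. Thus Lemma
\ref{lem:criterion} applies, with $K_0$ generated by the residues of $\omega$.
\end{proof}

\section{Finite poles of unbounded solutions}

\begin{Theorem}\label{thm:poles}
If $\mu_0>0$ and $n\geq1$, then $k=2$, $n=1$ and $k_1(r-1)\leq1$.
\end{Theorem}

The proof occupies this section. We assume $\mu=\mu_0>0$ and $n\geq1$, and fix an
admissible pair $(\mu,\sigma)$ with $\sigma\in(\Z+\Z\mu)^r$. By Theorem
\ref{thm:growth} we have $\mu\leq1$.

\begin{Lemma}\label{lem:split}
Fix $i$. There are orthogonal idempotents $\Pi_1,\ldots,\Pi_r$ of rank one in
$M_r(\K[[z-z_i]])$ which are horizontal in $z$ and $x$, and whose Taylor
coefficients have entries in $\delta^{-2}\C[x]$. There are polynomials $p_b(x)$
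such that the operators $\partial_j-\Lambda_j(z_i)$ are simultaneously gauge
equivalent over $\K$ to $\partial_j-\diag(\partial_jp_1,\ldots,\partial_jp_r)$.
\end{Lemma}

\begin{proof}
Put $\Pi_b=\widehat Y_iE_b\widehat Y_i^{-1}$. The eigenvalues of $A_{i,k_i}$ do
not depend on $x$, so $\Pi_b$ is defined over $\K$. By the proof of Lemma
\ref{lem:rigid}, the $\Pi_b$ are the only formal idempotents of rank one which are
horizontal in $z$. Hence
\[
 \Pi_b(z,x)=R(z,x)\Pi_b(z,x^0)R(z,x)^{-1},
\]
and the first assertion follows from (\ref{eq:delta}).

Apply $R(z_i,x)$ to a nonzero vector in the image of $\Pi_b(z_i,x^0)$. We obtain a
meromorphic solution of the equations in $x$ which spans a line defined over $\K$.
It is a rational vector times a meromorphic function with rational logarithmic
differential. So it is a rational vector times $e^{p_b}$.
\end{proof}

\begin{Lemma}\label{lem:nilp}
All the $W_j^0$ are nilpotent, $\mu=1$ and $k=2$. For all $i,j$ and $\rho>0$, and
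for either degree of \S\ref{ss:deg}, we have
\begin{equation}\label{eq:chi0}
 \chi_{j,\rho}(\Lambda_j(z_i))=\lambda^r .
\end{equation}
\end{Lemma}

\begin{proof}
By Lemmas \ref{lem:det} and \ref{lem:split},
\[
 \det(\lambda-W_j^0)=\chi_{j,\mu}(\Lambda_j(z_i))=\prod_b[\lambda-\partial_jp_b].
\]
So $\deg\partial_jp_b\leq\mu$, and the eigenvalues of $W_j^0$ are the parts of
degree $\mu$ of the polynomials $\partial_jp_b$. Suppose that $W_j^0$ is not
nilpotent. Then $\mu=1$. The eigenvalues lie in $\K$, and they are not all equal
because $\Tr W_j=0$.

Put $\zeta=z-z_i$, and for the moment give $\zeta$ the degree $1/2$. Let
$\widehat\K$ be the completion of $\K$ with respect to the degree. Let
$\mathcal O$ be the complete ring of series $\sum_{m\geq0}c_m\zeta^m$ over
$\widehat\K$ with $\deg c_m+m/2\to-\infty$. Make a gauge transformation by
$x_1^\sigma$ times a suitable matrix with homogeneous entries of degree zero.
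Then, with degrees of matrices taken for $\sigma=0$, we have
\[
 \Lambda_j=\begin{pmatrix}M_1&0\\0&M_2\end{pmatrix}+N,\qquad \deg N\leq\tfrac12,
\]
where $M_1$ and $M_2$ are matrices over $\K$, homogeneous of degree one, with no
common eigenvalue. The operator $Z\mapsto M_1Z-ZM_2$ has an inverse of degree
$-1$. So the equation
\[
 M_1Z-ZM_2=\partial_jZ-N_{12}-N_{11}Z+ZN_{22}+ZN_{21}Z
\]
has a solution of negative degree over $\mathcal O$, by successive approximation.
The same holds with the indices exchanged. As in the classical splitting lemma,
these two solutions decompose $\partial_j-\Lambda_j$ into two blocks over
$\mathcal O$. Let $\Pi\in M_r(\mathcal O)$ be the projector onto the first block.

There is no nonzero map between the blocks over $\widehat\K[[\zeta]]$ which is
horizontal in $x_j$. Indeed, its first nonzero Taylor coefficient $Z$ would
satisfy $\deg(M_1Z-ZM_2)\leq\deg Z+1/2$, or the same with the indices exchanged.
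So $\Pi$ commutes with all the $\Pi_b$, and is a sum of some of them.

Return to the original frame. The entries of the Taylor coefficients of $\Pi$ lie
in $\delta^{-2}\C[x]$, and their degrees tend to $-\infty$. So almost all of them
vanish. Thus $\Pi\neq0,1$ is an idempotent which is polynomial and horizontal in
$z$. By Lemma \ref{lem:rigid}, applied at a general $x$, it is diagonal and
commutes with $A$. This contradicts the connectedness of the graph of $A$.

Hence the $W_j^0$ are nilpotent and the $\partial_jp_b$ are constant. This gives
(\ref{eq:chi0}). By Lemma \ref{lem:min}, some polynomial $D_{j,a}$ has degree
$\mu$. So $\mu=1$, and $k=2$ by Theorem \ref{thm:growth}.
\end{proof}

The matrix $\Lambda_j$ is diagonal outside its $j$-th row and column, and $z$
occurs only in the $(j,j)$ entry. Taking the Schur complement, we obtain
\begin{equation}\label{eq:Schur}
 \chi_{j,\rho}(\Lambda_j(z))=[\cL_j-z]\prod_{b\neq j}[\lambda-D_{j,b}],
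\end{equation}
where
\[
 \cL_j=\partial_j-D_{j,j}+\sum_{b\neq j}B_{jb}(\partial_j-D_{j,b})^{-1}B_{bj}
\]
does not depend on $z$. Here $z$ may be a variable or a complex number.

\begin{Lemma}\label{lem:n1}
We have $n=1$.
\end{Lemma}

\begin{proof}
Suppose that $n\geq2$. By (\ref{eq:chi0}) and (\ref{eq:Schur}), $\cL_j-z_1$ and
$\cL_j-z_2$ have the same leading form. Their difference has degree zero, so
\[
 0<\deg(\cL_j-z_1)=r\rho-\sum_{b\neq j}\max\{\rho,\deg D_{j,b}\}.
\]
Taking $\rho<1/r$, we find that $D_{j,b}$ is constant for $b\neq j$. Since
$\Tr D_j=0$, all the $D_j^0$ vanish. This contradicts Lemma \ref{lem:min}.
\end{proof}

\begin{Lemma}\label{lem:irred}
We have $\deg D_{j,b}=1$ for all $b\neq j$.
\end{Lemma}

\begin{proof}
Put $\deg z=1$ again. Since $W_j^0$ is nilpotent,
\[
 \det(\lambda-\Lambda_j^0)=\lambda^r-z\prod_{b\neq j}(\lambda-D^0_{j,b}).
\]
Let $J_j=\{j\}\cup\{b\mid D^0_{j,b}\neq0\}$. The right hand side is
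$\lambda^{r-|J_j|}$ times a polynomial of degree $|J_j|$ in $\lambda$. The latter
is irreducible over $\K(z)$, being linear in $z$ with coprime coefficients.
By (\ref{eq:f}), its roots are the $f_{j,a}$ with $a\in J_j$, and $f_{j,a}=0$ for
$a\notin J_j$. The Galois group of $\K(z)$ permutes the joint eigenvalues
$(f_{1,a},\ldots,f_{r,a})$, and so it permutes the indices $a$. We see that $J_j$
is the orbit of $j$. In particular, $D^0_{j,a}=0$ unless $j$ and $a$ lie in the
same orbit. We must show that there is only one orbit.

Let $J$ be an orbit, and let $v$ be its characteristic vector. The matrix
$\sum_jD_j^0=\sum_jW_j^0$ is diagonal and nilpotent, hence zero. It follows that
$\sum_{j\in J}D^0_{j,a}=0$ for every $a$. So the derivative of $\ell$ along $v$ is
constant, and all the $D_j$ are constant along $v$.

Now use the degree along $v$. If the corresponding number $\mu_0$ were positive,
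the top parts of the $D_j$ would vanish. Those of the $W_j$ would be nilpotent, by
(\ref{eq:chi0}) and Lemma \ref{lem:det}(3). This is excluded by Lemma
\ref{lem:min}. So Lemma \ref{lem:Halphen} applies to $v$ and a general point
$x^1$. Since $n=1$, its idempotents are constant and diagonal by Lemma
\ref{lem:rigid}. The graph of $A(z,x^1)$ is connected, so there is only one of
them. Thus $z\diag(v)+W^\infty$ has only one eigenvalue, which forces
$J=\{1,\ldots,r\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poles}]
It remains to exclude $k_1(r-1)>1$. In that case we can choose $0<\nu<r-1$ such
that
\[
 k_1\nu>1+\rho,\qquad\text{where}\quad \rho=(r-1-\nu)/r\in(0,1).
\]
Put $\zeta=z-z_1$ and $\deg\zeta=-\nu$. By (\ref{eq:chi0}), (\ref{eq:Schur}) and
Lemma \ref{lem:irred},
\begin{equation}\label{eq:chi}
 \chi_{j,\rho}(\Lambda_j)=\lambda^r-\gamma_j\zeta,\qquad
 \chi_{j,\rho'}(\Lambda_j)=\lambda^r\quad(\rho'>\rho),
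\end{equation}
where $\gamma_j=\prod_{b\neq j}(-D^0_{j,b})\neq0$. The first polynomial is
irreducible over $\K(z)$. By Lemma \ref{lem:det} and the cyclic vector lemma, the
differential module $\partial_1-\Lambda_1$ over $\K(z)$ is irreducible.

We pass to the frame in which a solution $\psi$ has the components
$\psi_1,\partial_1\psi_1,\ldots,\partial_1^{r-1}\psi_1$. The rows of the gauge
matrix are $\beta_0=(1,0,\ldots,0)$ and
$\beta_{m+1}=\partial_1\beta_m+\beta_m\Lambda_1$. Since $\Lambda_1=zE_1+W_1$, the
row $\beta_m(z)-\beta_m(0)$ is a $\K[z]$-linear combination of
$\beta_0(0),\ldots,\beta_{m-1}(0)$. So the determinant lies in $\K$, and it is
nonzero by irreducibility. We keep the notation $A$, $\Lambda_j$ in the new frame.
Then $A$ is still a Laurent polynomial in $\zeta$ with a pole of order $k_1+1$,
and its leading coefficient $A_{1,k_1}$ has distinct constant eigenvalues.

Take degrees of matrices with respect to $(0,\rho,\ldots,(r-1)\rho)$ in place of
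$\sigma$. By Lemma \ref{lem:det}(2), the companion matrix $\Lambda_1$ has degree
$\rho$, and $\Lambda_1^0$ has the characteristic polynomial
$\lambda^r-\gamma_1\zeta$. So the centralizer of $\Lambda_1^0$ is a field
$\mathbf F$. If some $\Lambda_j$ had degree $\rho'>\rho$, its top part would be a
nonzero element of $\mathbf F$ by (\ref{eq:flat}). It would also be nilpotent, by
(\ref{eq:chi}) and Lemma \ref{lem:det}(3). Hence $\deg\Lambda_j\leq\rho$ and
$\deg\partial_z\Lambda_j\leq\rho+\nu$ for all $j$.

Let $\alpha=\deg A$. Since $A_{1,k_1}$ has a nonzero constant eigenvalue,
\[
 \alpha\geq(k_1+1)\nu>1+\rho+\nu .
\]
By (\ref{eq:flat}), $A^0$ is a nonzero element of $\mathbf F$. Moreover
\[
 \partial_j\Tr A^m=m\Tr(A^{m-1}\partial_z\Lambda_j)
\]
has degree less than $m\alpha-1$. So $\Tr(A^0)^m$ does not depend on $x$, and is a
constant multiple of $\zeta^{-m\alpha/\nu}$. Its pole has order at most
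$m(k_1+1)$. Since $A^0$ is not nilpotent, we get $\alpha=(k_1+1)\nu$ and
\[
 \Tr(A^0)^m=\zeta^{-m(k_1+1)}\Tr A_{1,k_1}^m\qquad(m\geq1).
\]
Thus $A^0$ has $r\geq2$ distinct eigenvalues in $\K(z)$. But an element of the
field $\mathbf F$ with an eigenvalue in $\K(z)$ is a scalar. This is a
contradiction.
\end{proof}

\section{Substitution of the times and proof of the main theorem}

\subsection{Deformation of the pole at infinity}

We return to the frame of \S3. Let $K_0$ be a countable field containing $t^0$ and
the coefficients of $A(z,x)$ and $\ell(x)$.

\begin{Proposition}\label{prop:subst}
There is a nonempty open subset $V_\infty$ of the preimage of $T_\infty$ in
$\widetilde T$ such that $\cV_{\tilde t}$ can be defined over $\overline{K_0(t)}$
for every $\tilde t\in V_\infty$.
\end{Proposition}

\begin{proof}
Put $\mu=1/(k-1)$ and $\deg z=\mu$. By Theorem \ref{thm:growth}, there is $\sigma$
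with $(k-1)\sigma\in\Z^r$ for which $\deg\Lambda_j\leq\mu$ and $\deg A\leq1$.
For $\epsilon=(\epsilon_0,\ldots,\epsilon_{k-1})\in(\C^r)^k$ we put
\[
 \xi(z)=x^0+\sum_{m=0}^{k-1}\epsilon_mz^m .
\]
Pull back the integrable connection $d-A\,dz-\sum\Lambda_jdx_j$ by
$(z,\epsilon)\mapsto(z,\xi(z))$. For fixed $\epsilon$ with
$[\delta](\epsilon_{k-1})\neq0$, we obtain a connection
\[
 \cM_\epsilon=\partial_z-A(z,\xi(z))-\sum_j\xi_j'(z)\Lambda_j(z,\xi(z)),
\]
defined over $K_0(\epsilon)$. By (\ref{eq:delta}), $R(z,\xi(z))$ is an isomorphism
from $\cV_{t^0}$ to $\cM_\epsilon$ which is meromorphic on $\C$.

\smallskip
\noindent\emph{Step 1: the exponential part at infinity.}
Apply the gauge transformation $z^{(k-1)\sigma}$. By the degree bounds, the
components of the pull-back along $z$ and $\epsilon_{m,j}$ become
\begin{equation}\label{eq:pull}
 L(\epsilon_{k-1})z^{k-1}+O(z^{k-2}),\qquad
 \Lambda_j^0(1,\epsilon_{k-1})z^{m+1}+O(z^m),
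\end{equation}
locally uniformly in $\epsilon$. Here
$L(x)=A^0(1,x)+(k-1)\sum_jx_j\Lambda_j^0(1,x)$. Fix $v$ with $[\delta](v)\neq0$
and put $\epsilon^\kappa=(0,\ldots,0,\kappa v)$ for $\kappa>0$. By homogeneity, as
$\kappa\to0$ we have
\begin{equation}\label{eq:limit}
 \kappa^{-\sigma}L(\kappa v)\kappa^\sigma\longrightarrow kU,\qquad
 \kappa^{-\sigma}\Lambda_j^0(1,\kappa v)\kappa^\sigma\longrightarrow E_j .
\end{equation}
So, for small $\kappa$ and for $\epsilon$ near $\epsilon^\kappa$, the matrix
$L(\epsilon_{k-1})$ has distinct eigenvalues close to the $ku_a$. The exponential
part $\diag(q_a(z;\epsilon))$ of $\cM_\epsilon$ then defines a point
$t(\epsilon)\in T_\infty$, which is an algebraic function of $\epsilon$ over
$K_0$.

The formal gauge transformation which diagonalizes the $z$-component also
diagonalizes the other components, by integrability. Hence (\ref{eq:pull}) gives
\[
 \frac{\partial q_a}{\partial\epsilon_{m,j}}=\varphi_{j,a}z^{m+1}+O(z^m),
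\]
where $\varphi_{j,a}$ is the eigenvalue of $\Lambda_j^0(1,\epsilon_{k-1})$ on the
$a$-th eigenline of $L(\epsilon_{k-1})$. By (\ref{eq:limit}), the matrix
$(\varphi_{j,a})$ is close to the identity. So the Jacobian matrix of
$\epsilon\mapsto t(\epsilon)$, of size $rk$, is block triangular and invertible.
Thus this map is a local biholomorphism, and $\epsilon$ is algebraic over
$K_0(t(\epsilon))$.

\smallskip
\noindent\emph{Step 2: the Stokes flags.}
There are constants $C$ and $s_0\geq2$ such that, for all $z$ and $|s|\geq s_0$,
\[
 \Bigl\|s^{-\sigma}\sum_jv_j\Lambda_j(z,x^0+sv)s^\sigma\Bigr\|
 \leq C(|z|+|s|^\mu).
\]
Integrate the equation for $R$ along a fixed path from $0$ to $s_0$ avoiding the
poles, then along the circle $|s|=s_0$, and then radially. Gronwall's inequality
gives
\[
 \log\|R(z,x^0+sv)^{\pm1}\|\leq C'\bigl(|z||s|+|s|^{1+\mu}\bigr)
 \qquad(|s|\geq s_0).
\]
For $s=\kappa z^{k-1}$, the right hand side is $C'(\kappa+\kappa^{1+\mu})|z|^k$.
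So the isomorphism from $\cV_{t^0}$ to $\cM_{\epsilon^\kappa}$ changes the growth
rate of any solution, on any ray, by at most $C'(\kappa+\kappa^{1+\mu})$. By
(\ref{eq:pull}) and Gronwall's inequality again, the passage from
$\epsilon^\kappa$ to a nearby $\epsilon$ changes it by
$O(|\epsilon-\epsilon^\kappa|)$.

Take $\kappa$ small, and then $\epsilon$ close to $\epsilon^\kappa$. The total
change is then less than half of the least gap between the growth rates of
$\cV_{t^0}$ on the rays of \S\ref{ss:RH}. So $R(z,\xi(z))$ respects the Stokes
flags, and $(*)$ gives $\cM_\epsilon\cong\cV_{\tilde t(\epsilon)}$. By Step 1, the
points $\tilde t(\epsilon)$ form an open set $V_\infty$ with the required
property.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:BD}, only (4)$\Rightarrow$(1) remains. We make the
reductions of \S3. If $\mu_0=0$, we apply Proposition \ref{prop:bounded}.
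If $n=0$, then $T=T_\infty$, and we apply Proposition \ref{prop:subst} and Lemma
\ref{lem:criterion}.

Otherwise Theorem \ref{thm:poles} gives $n=1$, and either $k_1=0$ or
$(r,k_1)=(2,1)$. In the first case the only time at the finite pole is $z_1$, and
it is moved by translations of $z$. In the second case the times at the finite
pole are $z_1$ and the distinct numbers $b_1,b_2$ in
$Q_1=\diag(b_1,b_2)/(z-z_1)$. They are moved transitively by the changes of
coordinate $z\mapsto\alpha z+\beta$ and by multiplying the solutions by scalars
$e^{\gamma/(z-z_1)}$.

These operations transport the monodromy and the Stokes data continuously. So, for
every $\tilde t\in\widetilde T$ near a given point of $V_\infty$, the connection
$\cV_{\tilde t}$ is obtained by them from some $\cV_{\tilde t'}$ with
$\tilde t'\in V_\infty$. Here $t'$, $\alpha$, $\beta$ and $\gamma$ are rational
over $K_0(t)$. By Proposition \ref{prop:subst}, $\cV_{\tilde t}$ can be defined
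over $\overline{K_0(t)}$. Lemma \ref{lem:criterion} completes the proof.
\end{proof}

\begin{Remark}
Suppose that $t^0$ and the initial value are defined over a number field. If the
solution is not algebraic, Theorem \ref{thm:main} says that infinitely many primes
occur in the denominators of its Taylor coefficients, already on the $x$-plane.
When $n\geq2$, or $n=1$ and $k\geq3$, this applies to every solution with a
nontrivial Stokes matrix, by Theorem \ref{thm:poles} and Proposition
\ref{prop:bounded}.
\end{Remark}

\begin{Remark}
For $r=2$, the equations (\ref{eq:JMU}) include the unramified nonresonant
degenerate Garnier systems, in any number of variables, which have a pole of order
at least three. The case $(r,k,k_1)=(2,2,1)$ allowed by Theorem \ref{thm:poles} is
the type of one of the three nonclassical algebraic solutions in
\cite[Theorem 1]{DL}.
\end{Remark}

\begin{thebibliography}{99}

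\bibitem{Bost} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over
number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem{DL} K.~Diarra and F.~Loray, \emph{Classification of algebraic solutions
of irregular Garnier systems}, Compos. Math. \textbf{156} (2020), 881--907.

\bibitem{DG} J.~J.~Duistermaat and F.~A.~Gr\"unbaum, \emph{Differential equations
in the spectral parameter}, Comm. Math. Phys. \textbf{103} (1986), 177--240.

\bibitem{Dwork} B.~Dwork, \emph{On the rationality of the zeta function of an
algebraic variety}, Amer. J. Math. \textbf{82} (1960), 631--648.

\bibitem{GUW} F.~Gesztesy, K.~Unterkofler and R.~Weikard, \emph{On a theorem of
Halphen and its application to integrable systems}, J. Math. Anal. Appl.
\textbf{251} (2000), 504--526.

\bibitem{JMU} M.~Jimbo, T.~Miwa and K.~Ueno, \emph{Monodromy preserving
deformation of linear ordinary differential equations with rational
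coefficients.~I}, Physica D \textbf{2} (1981), 306--352.

\bibitem{LL1} Y.~H.~J.~Lam and D.~Litt, \emph{Algebraicity and integrality of
solutions to differential equations}, arXiv:2501.13175.

\bibitem{LL2} Y.~H.~J.~Lam and D.~Litt, \emph{$p$-curvature and non-abelian
cohomology}, arXiv:2601.07933.

\bibitem{Mal} B.~Malgrange, \emph{Sur les d\'eformations isomonodromiques I, II},
Mathematics and Physics (Paris, 1979/1982), Progr. Math. \textbf{37},
Birkh\"auser, 1983, 401--438.

\bibitem{Miwa} T.~Miwa, \emph{Painlev\'e property of monodromy preserving
deformation equations and the analyticity of $\tau$ functions}, Publ. RIMS
\textbf{17} (1981), 703--721.

\bibitem{Mor} A.~Moriwaki, \emph{Arithmetic height functions over finitely
generated fields}, Invent. Math. \textbf{140} (2000), 101--142.

\bibitem{Palmer} J.~Palmer, \emph{Zeros of the Jimbo, Miwa, Ueno tau function},
J. Math. Phys. \textbf{40} (1999), 6638--6681.

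\bibitem{SK} M.~Sato and M.~Kashiwara, \emph{The determinant of matrices of
pseudo-differential operators}, Proc. Japan Acad. \textbf{51} (1975), 17--19.

\bibitem{Sibuya} Y.~Sibuya, \emph{Linear differential equations in the complex
domain: problems of analytic continuation}, Transl. Math. Monogr. \textbf{82},
Amer. Math. Soc., 1990.

\end{thebibliography}

\end{document}
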